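# Nonterminating basic hypergeometric identities are decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Hou and Mu gave a method that proves many nonterminating basic hypergeometric identities containing a free parameter. We give an algorithm that decides every polynomial identity among convergent proper $q$-hypergeometric multisums and infinite products, with or without free parameters. The algorithm computes a Sturm-type bound, that is, a number of coefficients whose agreement proves the identity. No modularity is assumed. The proof shows that every parameter-free series of this kind satisfies a linear difference system in the base $q$ itself, and establishes a quantitative uniqueness theorem for such systems.

## 1. Introduction

### 1.1 Previous results

The main theorem of Chen, Hou and Mu [CHM, Theorem 3.1] concerns the recurrence
$$f(z)=a_1(z)f(zq)+\dots+a_d(z)f(zq^d).$$
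Suppose that $a_i(z)=w_i+O(z)$, $\sum w_i=1$ and $\sum_{i\ge2}|w_i+\dots+w_d|<1$. Then a continuous solution is determined by $f(0)$. Together with the $q$-Zeilberger algorithm, this proves many classical identities. The method needs a free parameter, a suitable recurrence, and a separate proof of the limiting identity.

The strongest related results that I know are the following.

* **Terminating identities** are handled by Wilf–Zeilberger theory [WZ]. It proves a nonterminating identity once a finite version has been found [Pa, Si].
* **Recurrences with boundary values** were developed further by Chen and Xia [CX] and, for Nahm sums, by Goswami [Go]. These methods succeed when enough boundary values can be evaluated.
* **Sturm bounds** are known for modular forms [St] and for related classes, such as quasimodular forms of level one [Cr]. One must first know that the series belongs to the class.
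* **Quantum modularity.** Garoufalidis and Wheeler [GW] proved that the ${}_r\phi_{r-1}$ equation and three further modules have $SL_2(\mathbb Z)$-cocycles that continue across the real axis. They expect the same for all proper $q$-hypergeometric modules.

I know of no earlier decision procedure, even for identities of the form "one parameter-free sum equals one product". The Kanade–Russell identities modulo 9 were open for more than a decade, until Mizuno and Xia independently proved them by special arguments in 2026 (see [Mi]). Other identities have been checked through $q^{2000}$ and are stated as conjectures [N].

### 1.2 New results

Write $e(x)=e^{2\pi ix}$ and $\mathbb N=\{0,1,\dots\}$, and let $\mathbb H$ be the upper half-plane. In analytic statements, $q^a=e(a\tau)$ with $\tau\in\mathbb H$.

Let $z=(z_1,z_2,\dots)$ be a finite, possibly empty, list of indeterminates, called parameters. A *monomial* is an expression $\zeta q^az^m$, where $\zeta$ is a root of unity, $a\in\mathbb Q$, and $m$ is an integer vector. Its *order* is $a$, and it is *positive* if $a>0$.

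A *proper sum* is a series
$$\sum_{k\in\Pi\cap\mathbb Z^r}q^{Q(k)}u_1^{k_1}\cdots u_r^{k_r}\prod_i (v_i;q^{h_i})_{\ell_i(k)}^{\pm1}\tag{1}$$
with finitely many factors, where:

* $\Pi$ is a rational polyhedron and $Q$ is a rational quadratic form;
* $u_j$ and $v_i$ are monomials, and $h_i\in\mathbb Q_{>0}$;
* the $\ell_i$ are integral affine forms that are nonnegative on $\Pi$;
* no denominator vanishes, and $Q(k)+\sum_j k_j\operatorname{ord}u_j\to+\infty$ as $k\to\infty$ in $\Pi\cap\mathbb Z^r$.

Let $\mathcal H$ be the ring generated by rational functions of monomials, proper sums, the products $(v;q^h)_\infty$ with $v$ a monomial and $h\in\mathbb Q_{>0}$, and the inverses of the nonzero products. Its elements are formal Laurent series in some $q^{1/L}$, with coefficients rational in $z$.

**Theorem 1.** *There is an algorithm that, given an expression for $f\in\mathcal H$, computes a number $N$ with the following property: $f=0$ if and only if the coefficient of $q^a$ in $f$ vanishes for every $a\le N$. In particular, equality in $\mathcal H$ is decidable.*

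This covers all Nahm sums, all identities in Slater's list, the Kanade–Russell identities and the conjecture of [N]. Bilateral series are included by splitting the range and using $(v;q)_{-n}=(-q/v)^nq^{\binom n2}/(q/v;q)_n$.

It also covers analytic identities among ${}_r\phi_s$ and ${}_r\psi_s$ series with monomial entries. Their convergence conditions $|u|<1$ are linear inequalities in $\operatorname{Im}\tau$ and $\log|z_j|$, so they define a connected open set. If this set is nonempty, a substitution $z_j\mapsto q^{a_j}z_j$ with rational $a_j$ makes all the sums proper. By the identity theorem, the analytic and formal identities are then equivalent. Thus Theorem 1 applies to every identity in [CHM] that carries no termination proviso.

Theorem 1 follows from two further results. For an integer $P\ge3$ put
$$\gamma\tau=P-1/\tau,\qquad \omega=\tfrac12\big(P+\sqrt{P^2-4}\big).$$
Then $\omega$ is the attracting fixed point of $\gamma$.

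**Theorem 2.** *Let $f\in\mathcal H$ have no parameters. After multiplication by a nonzero polynomial in some $q^{1/L}$, it becomes a power series in $q^{1/L}$ that is the first component of a holomorphic map $u:\mathbb H\to\mathbb C^n$ satisfying*
$$u(\tau)=A(\tau)\,u(\gamma\tau)\qquad(\tau\in U\cap\mathbb H)\tag{2}$$
*for some $P$. Here $U$ is a disc centred at the real point $\omega$, and $A$ is a bounded holomorphic matrix on all of $U$. One can compute the polynomial, $L,n,P,U$, a bound for $A$, and bounds for $u$ on compact subsets of $\mathbb H$.*

**Theorem 3.** *Let $u:\mathbb H\to\mathbb C^n$ be holomorphic and satisfy (2), with $A$ bounded and holomorphic on $U$. Suppose that $u_1=\sum_{m\ge0}a_mq^{m/L}$. From $L,n,P,U$, a bound for $A$, and bounds for $u$ on compact sets, one can compute $C,\varepsilon>0$ such that, for every $N$,*
$$a_0=\dots=a_{N-1}=0\quad\Longrightarrow\quad |a_N|\le Ce^{-\varepsilon N}.$$

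In a suitable coordinate, (2) reads $u(w)=A(w)u(\lambda w)$, which is the system form of the recurrence in [CHM]. Theorem 3 takes the place of their uniqueness theorem. It imposes no condition on $A(0)$ and needs no limit value at the fixed point.

**Limitations.** The bound $N$ is very large. I give no complexity estimate and do not settle any particular open identity. Theorem 2 is local and involves one $\gamma$, so it does not prove the full modularity expected in [GW].

## 2. Proof of Theorem 3

The idea is that (2) carries the smallness of $u_1$ towards the real axis with little loss, whereas $|q|^{N}$ stops being small there. The rank argument in Step 2 is in the spirit of Shidlovskii's lemma.

Put $w=K(\tau-\omega)/(\tau-\omega^{-1})$. Choose $K>0$ so large that $|w|\le3$ corresponds to a subset of $U$ of diameter less than $1$. This coordinate preserves $\mathbb H$ and turns $\gamma$ into $w\mapsto\lambda w$, where $\lambda=\omega^{-2}$. We regard $u$ and $A$ as functions of $w$.

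On $|w|\le3$ the function $p(w)=e(\tau/L)$ is injective, and $\big|\log|p(w)|\big|\le\kappa|w|$ for a computable $\kappa$. Put
$$f(p)=\sum a_mp^m,\qquad f_i(w)=f(p(\lambda^iw))=u_1(\lambda^iw).$$
Let $E$ be the closed disc with centre $\sqrt{-1}/2$ and radius $1/4$. Write $\langle\cdot\rangle$ for the mean over $E$ with respect to area. The letter $C$ denotes computable constants independent of $N$.

We use the following form of the sub-mean inequality. If $\psi\le0$ is subharmonic on a disc with centre $w_0$ and radius $R$, and $E'$ is a measurable subset of that disc, then
$$\int_{E'}\psi\ge\pi R^2\psi(w_0).\tag{3}$$

Assume that $a_0=\dots=a_{N-1}=0$ and $a_N\ne0$.

**Step 1: constants.** Choose $r_0<1$ with $|p(\lambda^iw)|\le r_0$ for $w\in E$ and $0\le i\le n$. Schwarz's lemma on $|p|\le\sqrt{r_0}$ gives
$$|f_i|\le Ce^{-\delta_{n+1}N}\ \text{ on }E\quad(0\le i\le n),\qquad \delta_{n+1}=\tfrac12\log(1/r_0).\tag{4}$$
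For $\rho=n,n-1,\dots,0$, choose first $s_\rho\in\mathbb N$ and then $\delta_\rho>0$ such that
$$\kappa\lambda^{s_\rho}\le\frac{\delta_{\rho+1}}4,\qquad 64\,\delta_\rho\sum_{l=0}^{s_\rho}\big(1+l\log_3(1/\lambda)\big)\le\frac{\delta_{\rho+1}}2.\tag{5}$$
These choices do not depend on $N$, and $\delta_0<\dots<\delta_{n+1}$.

**Step 2: an approximate scalar recurrence.** Put $v(w)=\max(1,\sup\|A\|)^n\,u(\lambda^nw)$. Iterating (2) gives
$$f_i(w)=X_i(w)v(w)\qquad(0\le i\le n).$$
The row vectors $X_i$ are holomorphic on $|w|\le3$ and have Euclidean norm at most $1$. By Hadamard's inequality, every minor formed from them is bounded by $1$ there.

Let $\Delta_\rho$ be the largest modulus on $|w|\le1$ of a $\rho\times\rho$ minor of $X_0,\dots,X_{\rho-1}$. Put $\Delta_0=1$ and $\Delta_{n+1}=0$. Take the largest $\rho\le n$ with $\Delta_\rho\ge e^{-\delta_\rho N}$, and write $\delta=\delta_{\rho+1}$. Then $\Delta_{\rho+1}\le e^{-\delta N}$.

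Let $h$ be a minor attaining $\Delta_\rho$, with column set $I$. (If $\rho=0$, then $h=1$.) Consider the determinant with rows $(X_{i,I},f_i)$ for $0\le i\le\rho$. Since $f_i=X_iv$, linearity in the last column bounds it by $\Delta_{\rho+1}\|v\|_1$. Expanding along that column gives
$$|hf_\rho|\le\sum_{i<\rho}|f_i|+e^{-\delta N}\|v\|_1\qquad(|w|\le1,\ \operatorname{Im}w>0).\tag{6}$$

**Step 3: iteration.** Put $H_s(w)=\prod_{l=0}^sh(\lambda^lw)$ and $H_{-1}=1$. We claim that, for $-1\le s\le s_\rho$,
$$|H_sf_i|\le Ce^{-\delta N}\ \text{ on }E\qquad(0\le i\le\rho+s).\tag{7}$$
For $s=-1$ this follows from (4). For the inductive step, evaluate (6) at $\lambda^sw$, multiply by $|H_{s-1}(w)|$, and use $|h|\le1$.

Next we bound $h$ from below on average. The three circles theorem for the radii $\lambda^l,1,3$ gives
$$\log\max_{|w|\le\lambda^l}|h|\ge-\big(1+l\log_3(1/\lambda)\big)\delta_\rho N.$$
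Apply (3) to $\log|h(\lambda^lw)|$ with $R=2$, where $w_0$ is a maximum point of this function in $|w|\le1$. Since $E$ has area $\pi/16$,
$$\langle\log|h(\lambda^lw)|\rangle\ge-64\big(1+l\log_3(1/\lambda)\big)\delta_\rho N.$$
Put $J=\rho+s_\rho$. By (7) and the second inequality in (5), $\langle\log|f_J|\rangle\le C-\delta N/2$. For $g(p)=f(p)/p^N$, the first inequality in (5) then gives
$$\langle\log|g(p(\lambda^Jw))|\rangle\le C-\delta N/4.\tag{8}$$

**Step 4: the leading coefficient.** Choose
$$0<\theta\le\frac1{16}\min_{w\in E}\Big|\frac{d}{dw}\,p(\lambda^Jw)\Big|^2.$$
Then choose $r<1$ such that the disc $|p|\le r$ contains $p(\lambda^JE)$ and $\log(1/r)\le\theta\delta/8$. Let $M\ge1$ bound $|f|$ on this disc. By the maximum principle, the function
$$\psi=\log|g|-\log M+N\log r$$
is nonpositive there. Also $\psi\le\log|g|$. By (3), a change of variables and (8),
$$\psi(0)\le\frac1\pi\int_{p(\lambda^JE)}\psi\le\theta\,\langle\psi(p(\lambda^Jw))\rangle\le\theta\,(C-\delta N/4).$$
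Since $g(0)=a_N$, we obtain
$$\log|a_N|\le\log M+\theta C-\theta\delta N/8.$$
We do not need to determine $\rho$: take the worst constants over $\rho=0,\dots,n$. ∎

## 3. Reduction to coefficients of products

This section is a systematic form of the classical constant term method. A *basic coefficient* is a series
$$c(k;u)=[t^k]\prod_{i=1}^n(u_it^{m_i};q)_\infty^{\epsilon_i}.\tag{9}$$
Here $t=(t_1,\dots,t_d)$ are auxiliary variables, $k,m_i\in\mathbb Z^d$, $\epsilon_i=\pm1$, and the $u_i$ are positive monomials free of $t$. The product is expanded in powers of $q$.

Let $\mathcal C$ be the set of finite sums of terms (monomial) × (basic coefficient), with any parameters. It is a ring, because different factors can use disjoint auxiliary variables. It is closed under extracting the coefficient of a power of a parameter.

**Proposition 4.** *Given $f\in\mathcal H$, one can compute a nonzero finite sum of monomials $g$ and an expression for $gf$ as an element of $\mathcal C$.*

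*Proof.* It suffices to treat the generators of $\mathcal H$. Below, $x,y,x_j$ stand for $q^\eta$ times fresh auxiliary variables, where $\eta>0$ is a sufficiently small rational number. CT is the constant term in those variables.

**Products.** If $u$ is positive, then $1/(1-u)=(qu;q)_\infty/(u;q)_\infty\in\mathcal C$. For $h=a/b$ with positive integers $a,b$,
$$(x^a;q^h)_\infty=\prod_{\zeta^a=1}\prod_{j=0}^{b-1}(\zeta q^{j/b}x;q)_\infty,\qquad (u;q^h)_\infty^{\pm1}=\operatorname{CT}\frac{(x^a;q^h)_\infty^{\pm1}}{1-ux^{-a}}.$$
So $(u;q^h)_\infty^{\pm1}\in\mathcal C$. If $u$ is not positive, first split off finitely many factors.

**Admissible sequences.** Consider a sequence $g(n)$, $n\in\mathbb N^s$, of series without negative powers of $q$. Call it *admissible* if $G(u)=\sum g(n)u^n$ lies in $\mathcal C$, computably, for all tuples $u$ of positive monomials. The constant sequence $1$ is admissible. The formulas
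$$\sum_n g(n)g'(n)u^n=\operatorname{CT}\,G(x)G'(u/x),$$
$$\sum_n g\Big(l_0+\sum_jn_jl_j\Big)u^n=\operatorname{CT}\frac{x^{-l_0}G(x)}{\prod_j(1-u_jx^{-l_j})}\qquad(l_j\in\mathbb N^s)$$
show that admissibility is preserved by products and by affine substitutions with coefficients in $\mathbb N$.

Let $p=q^h$. Kronecker's special case of Ramanujan's ${}_1\psi_1$ sum is
$$\Big(\sum_{j,n\ge0}-\sum_{j,n<0}\Big)p^{jn}x^jy^n=\frac{(p,p,xy,p/(xy);p)_\infty}{(x,p/x,y,p/y;p)_\infty}.$$
Divide by $(1-u_1/x)(1-u_2/y)$ and take CT. This shows that $p^{jn}$ is admissible. Hence $q^{Q(n)}$ is admissible whenever $Q$ has nonnegative coefficients.

The coefficients $b^\pm(j)$ in $(X;p)_\infty^{\pm1}=\sum b^\pm(j)X^j$ are admissible by the first part of the proof. For positive $v$, the identity
$$(v;p)_n^{\pm1}=(v;p)_\infty^{\pm1}\sum_{j\ge0}b^\mp(j)\,p^{jn}v^j$$
then shows that $(v;p)_n^{\pm1}$ is admissible.

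It follows that (1) lies in $\mathcal C$ in the following *special case*: the range is $\mathbb N^s$, the form $Q$ has nonnegative coefficients, and all $u_j,v_i$ are positive. The coefficients of the $\ell_i$ then lie in $\mathbb N$ automatically.

**Reduction to the special case.** We use a standard consequence of triangulation. The lattice points of a rational polyhedron form a computable finite disjoint union of sets $k_0+\mathbb Nw_1+\dots+\mathbb Nw_s$, with linearly independent $w_i$. So we may assume that the range is $\mathbb N^s$. Convergence forces $Q\ge0$ on the orthant.

Let $B$ be the symmetric bilinear form of $Q$. Call a cone *good* if $B(w,w')\ge0$ for all $w,w'$ in it. We claim that a rational simplicial cone on which $Q\ge0$ is a finite union of good rational cones.

If $Q>0$ away from the origin, any sufficiently fine subdivision works, by uniform continuity. Otherwise $Q$ has a zero $w\ne0$. Since $w$ is a minimum point, $B(w,\cdot)$ vanishes on the smallest face containing $w$. These are rational linear conditions, so a rational zero $w$ exists and can be found by linear programming. Minimality also gives $B(w,\cdot)\ge0$ on the whole cone. The cone is the union of the sets $\mathbb R_{\ge0}w+F$ over its facets $F$. If $F'\subset F$ is good, then so is $\mathbb R_{\ge0}w+F'$. The claim follows by induction on the dimension.

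Cut $\mathbb N^s$ along the hyperplanes defining these good cones, and decompose each piece as before. The generators $w_i$ of each new set lie in one good cone. So we may assume that $Q$ has nonnegative coefficients.

If the coefficient of $n_j^2$ is zero, convergence forces $u_j$ to be positive. Hence the shift $n\mapsto n+(K,\dots,K)$, with $K$ large, makes every $u_j$ positive. By $(v;p)_{K+l}=(v;p)_K(vp^K;p)_l$, it also makes $v_i$ positive for every nonconstant $\ell_i$, at the cost of a rational factor. Constant $\ell_i$ contribute rational factors. The terms omitted by the shift form finitely many sums with fewer indices, and we finish by induction. ∎

## 4. Linear relations among basic coefficients

Fix the vectors $m_i$ and signs $\epsilon_i$ in (9), and put $Mj=\sum j_im_i$. By inserting factors $(qt_l;q)_\infty/(qt_l;q)_\infty$, we may assume that $d\ge1$ and that $M:\mathbb Z^n\to\mathbb Z^d$ is onto.

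The next lemma uses Bernstein's dimension count, as in [WZ, Sa]. We include a proof because the relations must remain valid at special values of $u$.

**Lemma 5.** *Let $u^0$ be a tuple of positive monomials, and let $K=\mathbb Q(q,u^0)$.*

*(a) Consider the series $c(k;q^bu^0)$ for $k\in\mathbb Z^d$ and $b\in\mathbb N^n$, where $q^bu^0=(q^{b_i}u_i^0)_i$. One can enumerate a set of true $K$-linear relations among them with the following property: for some $\rho$, any $\rho+1$ of the series satisfy a nontrivial relation in the set.*

*(b) Let $\mathbf e_d$ be the last unit vector. For each $k$ one can compute a nontrivial linear recurrence for $l\mapsto c(k+l\mathbf e_d;u^0)$, with coefficients in $K[q^l]$, valid for all $l\in\mathbb Z$.*

*Proof.* **Generic values.** First let the $u_i$ be indeterminates. By Euler's expansions,
$$c(k;u)=\sum_{Mj=k}T(j),\qquad T(j)=\prod_iT_i(j_i).$$
Here $T_i(j)=u_i^j/(q;q)_j$ if $\epsilon_i=-1$, and $T_i(j)=(-u_i)^jq^{\binom j2}/(q;q)_j$ if $\epsilon_i=1$. In both cases $T_i(j)=0$ for $j<0$.

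Let $W$ be the $\mathbb Q(q,u)$-algebra of operators with basis $q^{b\cdot j}S^a$ for $a,b\in\mathbb Z^n$, where $S^a$ shifts $j$ by $a$. On all of $\mathbb Z^n$, the term $T$ is annihilated by
$$E_i=(1-q^{j_i+1})S_i-u_i\qquad\text{or}\qquad E_i=(1-q^{j_i+1})S_i+u_iq^{j_i},$$
according as $\epsilon_i=-1$ or $1$.

Put $\mathcal N=W/\sum WE_i$. Let $\mathcal N_r$ be the span of the basis elements with all exponents in $[-r,r]$. For $n=1$, since $W$ is a domain,
$$\dim\mathcal N_r\le(2r+1)^2-(2r-1)^2=8r.$$
Taking tensor products gives $\dim\mathcal N_r=O(r^n)$ in general. This estimate survives a change of basis of $\mathbb Z^n$, so we use coordinates $j=(j',k)$ with $k=Mj$.

For a coordinate of $j'$, let $X_i$ be the shift and $Y_i$ multiplication by $q$ to that coordinate. For a coordinate of $k$, let $X_i$ be multiplication by $q$ to that coordinate and $Y_i$ the inverse shift. Then $X_iY_i=qY_iX_i$, operators with different indices commute, and $X_n=q^{k_d}$.

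For $s\le n$ put $\mathcal N^{(s)}=\sum_{i\le s}(X_i-1)\mathcal N$. We claim that
$$\dim\big(\text{image of }\mathcal N_r\text{ in }\mathcal N/\mathcal N^{(s)}\big)=O(r^{n-s}).\tag{10}$$
Let $v_1,\dots,v_D\in\mathcal N_r$ be independent modulo $\mathcal N^{(s)}$. For $a\in\{0,\dots,r-1\}^s$, let $\pi_a(X_1,\dots,X_s)$ be the Lagrange polynomial, of degree less than $r$ in each variable, with $\pi_a(q^{a'})=\delta_{aa'}$ on this grid. Then
$$Y^{-a'}\pi_a(X)Y^av_l=\pi_a(q^{a'}X)Y^{a-a'}v_l\equiv\delta_{aa'}v_l\pmod{\mathcal N^{(s)}}.$$
So the $Dr^s$ elements $\pi_a(X)Y^av_l$ of $\mathcal N_{2r}$ are independent. This proves (10).

Define $\Lambda_k(v)=\sum_{Mj=k}(vT)(j)$ for $v\in\mathcal N$. These sums converge formally in $u$.

For (a), the functional $\Lambda_0$ kills $\mathcal N^{(n)}$, and $c(k;q^bu)=\Lambda_0(S^aq^{b\cdot j})$ when $Ma=k$. By (10), $\mathcal N/\mathcal N^{(n)}$ has finite dimension $\rho$. This gives the required relations.

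For (b), every $\Lambda_{l\mathbf e_d}$ kills $\mathcal N^{(n-1)}$. Fix $a$ with $Ma=k$. By (10), for large $r$ the elements $X_n^iY_n^{i'}S^a$ with $0\le i,i'\le r$ are dependent modulo $\mathcal N^{(n-1)}$. Applying $\Lambda_{l\mathbf e_d}$ gives a relation among the series $q^{il}c(k+(l-i')\mathbf e_d;u)$ with coefficients independent of $l$.

In both cases a dependence is witnessed by a finite identity in $W$, so it can be found by enumeration.

**Specialization.** Write a relation as $\sum_\nu p_\nu(u)c_\nu(u)=0$, with $p_\nu\in\mathbb Q[q,u]$ not all zero. Up to a power of $q$, each $c_\nu$ lies in $\mathbb Z[[q,u]]$. So $c_\nu$ and its derivatives can be evaluated at the positive monomials $u^0$.

Take a partial derivative $\partial$ in $u$ of least total order such that some $\partial p_\nu(u^0)\ne0$. Leibniz's rule gives the nontrivial relation $\sum_\nu\partial p_\nu(u^0)\,c_\nu(u^0)=0$. ∎

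## 5. The transformation $\tau\mapsto-1/\tau$

Keep $m_i$ and $\epsilon_i$ fixed, and fix $L\ge1$. For $\alpha,\beta\in(\frac1L\mathbb Z)^n$ with all $\alpha_i>0$, let $c_k^{\alpha,\beta}(\tau)$ be (9) with $u_i=e(\beta_i)q^{\alpha_i}$. It depends on $\beta$ only modulo $\mathbb Z^n$. It is a Fourier coefficient of the product on the torus $|t_j|=1$, it is holomorphic on $\mathbb H$, and
$$|c_k^{\alpha,\beta}(\tau)|\le\prod_i(|q|^{\alpha_i};|q|)_\infty^{-1}.\tag{11}$$

**Proposition 6.** *Let $c=c_{k^*}^{\alpha,\beta}$. One can compute $\omega_0$ with the following property. For every real algebraic $\omega\ge\omega_0$ there are a representative $\beta$ with all $\beta_i<0$, a disc $U$ centred at $\omega$, and finitely many bounded holomorphic functions $A_k$ on $U$, such that*
$$c(\tau)=\sum_kA_k(\tau)\,c_k^{1-\beta,\,\alpha}(-1/\tau)\qquad(\tau\in U\cap\mathbb H).$$
*The vector $\beta$, the disc, the set of indices $k$ and bounds for the $A_k$ are computable.*

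The use of integrals of Faddeev's function to relate series in $e(\tau)$ and $e(-1/\tau)$ comes from [GK, GW]. The patching in Step 5 is modelled on the Čech–de Rham argument [BT, §§8–9].

*Proof.* Write $\tilde q^{\,a}=e(-a/\tau)$ and $b=\sqrt\tau$.

**Step 1: Faddeev's function.** For $\operatorname{Re}\tau>0$ and $0<\operatorname{Re}(y/b)<\operatorname{Re}(b+1/b)$, put
$$\phi(y)=\exp\int_{\mathbb R+i\eta}\frac{e^{ys/b}}{(e^{s/b}-1)(e^{bs}-1)}\frac{ds}s,$$
with $\eta>0$ small. This function is holomorphic and nonzero in $(y,\tau)$. For $\operatorname{Im}\tau>0$ we have Faddeev's product formula
$$\phi(y)=\frac{(e(y);q)_\infty}{(\tilde q\,e(y/\tau);\tilde q)_\infty}.\tag{12}$$
See [Fa] or [AK, Appendix A]; in the notation of [AK], $\phi(y)=\Phi_b(iy/b-c_b)$. Formula (12) and analytic continuation give
$$\phi(y)/\phi(y+1)=1-e(y/\tau).\tag{13}$$

Suppose that $\tau$ lies in a small disc around a positive number, and that $\operatorname{Re}(y/b)$ stays a fixed distance from both ends of its allowed interval. Then
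$$|\phi(y)|^{\pm1}\le Ce^{C|y|}\tag{14}$$
with computable $C$. To see this, put $\xi=y/b$. If $\operatorname{Im}\xi\ge0$, the integral is bounded. If $\operatorname{Im}\xi\le0$, move the contour to $\mathbb R-i\eta$, where the integral is again bounded. The pole at $0$ contributes $-\pi i\xi^2+O(1+|\xi|)$. Its real part is $O(1+|\xi|)$, because $\operatorname{Re}\xi$ is bounded.

**Step 2: factoring the integrand.** Put $\mu=\max_i\|m_i\|_1$ and $R=(d+1)\mu+2$. Choose the representatives $\beta_i$ so that
$$R\le\alpha_i\omega+\beta_i<R+1.$$
Since $\alpha_i>0$, for all large $\omega$ we have
$$\omega>2R,\qquad \beta_i<0,\qquad 1-\beta_i>(d+2)\mu.\tag{15}$$
This defines $\omega_0$.

For $x\in\mathbb C^d$ put $y_i=m_i\cdot x+\alpha_i\tau+\beta_i$ and $\tilde t_j=e(x_j/\tau)$. Define
$$\Phi(x)=e(-k^*\cdot x)\prod_i\phi(y_i)^{\epsilon_i},\qquad \tilde F=\prod_i\big(e(\alpha_i)\tilde q^{\,1-\beta_i}\tilde t^{\,m_i};\tilde q\big)_\infty^{\epsilon_i}.$$
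By (12), $\Phi\tilde F=e(-k^*\cdot x)\prod_i(e(y_i);q)_\infty^{\epsilon_i}$. So $\Phi\tilde F$ is $\mathbb Z^d$-periodic, and
$$c(\tau)=\int_{[0,1]^d}\Phi\tilde F\,dx.\tag{16}$$
By (15), $\tilde F$ is holomorphic on $|\tilde q|^{d+2}\le|\tilde t_j|\le|\tilde q|^{-d-2}$. Hence, for each fixed $\tau\in\mathbb H$,
$$\tilde F=\sum_k\tilde c_k\tilde t^{\,k},\qquad \tilde c_k=c_k^{1-\beta,\alpha}(-1/\tau)=O\big(|\tilde q|^{(d+2)\|k\|_1}\big).\tag{17}$$

For $0\le r\le d$ put
$$\Psi_r=\Phi\cdot\prod_i\prod_{|l|\le r\mu}\big(1-e((y_i+l)/\tau)\big)^{-r},$$
so that $\Psi_0=\Phi$. By (13), $\Psi_r$ is $e(-k^*\cdot x)$ times a product of factors $\phi(y_i+l)^{\pm1}$ with $|l|\le d\mu+1$.

Consider $x=a+\sqrt{-1}\,bs$ with $a\in[0,1]^d$ and $s\in\mathbb R^d$. Then $\operatorname{Re}((y_i+l)/b)$ does not depend on $s$. At $\tau=\omega$ it lies in $[1/\sqrt\omega,\,2R/\sqrt\omega]$, which is inside the allowed interval by (15). So there is a disc $U$ centred at $\omega$ such that, for $\tau\in U$ and all these $x$, the functions $\Psi_r$ are holomorphic and
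$$|\Psi_r(x)|\le Ce^{C\|s\|_1}.\tag{18}$$

**Step 3: difference operators.** Fix $\tau\in U\cap\mathbb H$, and let $T_j$ be the shift $x_j\mapsto x_j+1$. By (13), $T_j\Phi/\Phi$ is a product of factors $(1-e((y_i+l)/\tau))^{\pm1}$ with distinct pairs $(i,l)$ and $|l|\le\mu$. It follows that, for $r<d$,
$$p_r=\Psi_r/\Psi_{r+1}\qquad\text{and}\qquad p_{r,j}=(T_j\Psi_r)/\Psi_{r+1}$$
are Laurent polynomials in $\tilde t$ and $\tilde q^{1/L}$. Let $\nu$ bound the absolute values of all their exponents in $\tilde t$.

On formal bilateral series $g=\sum g_k\tilde t^{\,k}$ define
$$D_j^{(r)}g=p_r\,g-p_{r,j}\sum_k\tilde q^{-k_j}g_k\tilde t^{\,k}.$$
This operator moves each exponent by at most $\nu$. For a Laurent polynomial $g$,
$$\Psi_{r+1}D_j^{(r)}g=(1-T_j)(\Psi_rg).\tag{19}$$
Hence $D_i^{(r+1)}D_j^{(r)}=D_j^{(r+1)}D_i^{(r)}$ on monomials, and therefore on all series. The periodicity of $\Phi\tilde F$, together with (17), gives $D_j^{(0)}\tilde F=0$.

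An *$r$-cochain* is an alternating function $g(j_1,\dots,j_r)$ of indices in $\{1,\dots,d\}$, with values in bilateral series. Put
$$(\delta g)(j_0,\dots,j_r)=\sum_{h=0}^r(-1)^hD_{j_h}^{(r)}g(j_0,\dots,\widehat{j_h},\dots,j_r)$$
for $r<d$, and $\delta g=0$ for $r=d$. Then $\delta\delta=0$ and $\delta\tilde F=0$.

**Step 4: integrals.** For $J\subset\{1,\dots,d\}$, let $\Gamma_{J,k}$ be the product of the following paths:

* the segment $[0,1]$, for $j\notin J$;
* the ray from $0$ in the direction $\operatorname{sgn}(k_j)\sqrt{-1}\,b$, for $j\in J$.

On such a ray, $|\tilde t_j^{\,k_j}|=\exp(-2\pi|k_js_j|\operatorname{Re}(1/b))$. By (18), there is a computable $K_0\ge1$ such that
$$I_J(\tilde t^{\,k})=\int_{\Gamma_{J,k}}\Psi_{|J|}\,\tilde t^{\,k}\,dx$$
converges uniformly for $\tau\in U$ whenever $|k_j|\ge K_0$ for all $j\in J$. For all other $k$, put $I_J(\tilde t^{\,k})=0$.

Each $I_J(\tilde t^{\,k})$ is holomorphic on **all of $U$**, with a computable bound.

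For fixed $\tau\in U\cap\mathbb H$ we have $I_J(\tilde t^{\,k})=O(|\tilde q|^{-\|k\|_1})$. We extend $I_J$ termwise to series. Every series used below arises from $\tilde F$ by deleting terms and applying at most $d$ operators $D$. Each $D$ worsens the bound (17) by a factor $O(|\tilde q|^{-\|k\|_1})$. So all the resulting sums converge absolutely.

Let $j\in J$, and suppose that $g$ is supported where $|k_l|\ge K_0+\nu$ for all $l\in J$. Then
$$I_J\big(D_j^{(|J|-1)}g\big)=I_{J\setminus\{j\}}(g).\tag{20}$$
It suffices to check this for $g=\tilde t^{\,k}$. All monomials of $D_jg$ use the same contour $\Gamma_{J,k}$. By (19), the integral in $x_j$ is the integral of $\Psi_{|J|-1}g$ along the ray from $0$, minus its integral along the parallel ray from $1$. By Cauchy's theorem and (18), this equals the integral over $[0,1]$.

For an $r$-cochain $g$, put $I_{j_1\dots j_r}(g)=I_{\{j_1,\dots,j_r\}}(g(j_1,\dots,j_r))$. This is alternating in the indices. If $g$ is supported where $|k_{j_h}|\ge K_0+\nu$ for $h=0,\dots,r$, then
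$$I_{j_0\dots j_r}(\delta g)=\sum_{h=0}^r(-1)^hI_{j_0\dots\widehat{j_h}\dots j_r}(g).\tag{21}$$
For distinct indices this follows from (20). If an index is repeated, both sides vanish by alternation.

**Step 5: patching.** Put $K_1=K_0+(d+1)\nu$. Let $\chi_j$ be the operator that keeps the monomials $\tilde t^{\,k}$ for which $j$ is the first index with $|k_j|\ge K_1$, and deletes the others. Then $\chi_*=1-\sum_j\chi_j$ keeps only the finitely many monomials with $\|k\|_\infty<K_1$. Define
$$S_0=I_\emptyset(\tilde F),\qquad S_r=\sum_{j_1,\dots,j_r=1}^dI_{j_1\dots j_r}\big(\delta\chi_{j_1}\cdots\delta\chi_{j_r}\tilde F\big).$$
By (16), $S_0=c(\tau)$. By alternation, $S_{d+1}=0$.

For $r\le d$, the cochain $\chi_{j_0}\delta\chi_{j_1}\cdots\delta\chi_{j_r}\tilde F$ is supported where $|k_{j_h}|\ge K_1-d\nu$ for every $h$. So (21) applies and gives
$$S_{r+1}=\sum_{h=0}^r(-1)^h\sum_{j_0,\dots,j_r}I_{j_0\dots\widehat{j_h}\dots j_r}\big(\chi_{j_0}\delta\chi_{j_1}\cdots\delta\chi_{j_r}\tilde F\big).$$
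In the $h$-th term, sum over $j_h$ first. This replaces $\chi_{j_h}$ by $1-\chi_*$. For $h=0$, the "$1$" contributes $S_r$. For $h>0$ it contributes zero, because $\delta\delta=0$ and $\delta\tilde F=0$.

Thus $S_r-S_{r+1}$ is a finite signed sum of terms that each contain $\chi_*$. In such a term, $I$ is applied to a Laurent polynomial with exponents in $\|k\|_\infty<K_1+d\nu$. The coefficients of this polynomial are linear combinations of the $\tilde c_k$ with $\|k\|_\infty<K_1+d\nu$, weighted by explicit Laurent polynomials in $\tilde q^{1/L}$. Therefore
$$c(\tau)=\sum_{r=0}^d(S_r-S_{r+1})=\sum_{\|k\|_\infty<K_1+d\nu}A_k(\tau)\,\tilde c_k.$$
Each $A_k$ is an explicit finite sum of integrals $I_J(\tilde t^{\,k'})$ times Laurent polynomials in $\tilde q^{1/L}$. It is holomorphic on $U$, with a computable bound. ∎

## 6. Proofs of Theorems 2 and 1

### Proof of Theorem 2

By Proposition 4, after multiplying by a polynomial we may assume that $f\in\mathcal C$ and that its monomial coefficients have nonnegative order. Choose $L$ so that all exponents lie in $\frac1L\mathbb Z$ and all roots of unity are $L$-th roots.

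Let $\mathcal F$ be the family of all $c_k^{\alpha,\beta}$ with this $L$, for the finitely many data $(m_i,\epsilon_i)$ occurring in $f$. Put $K=\mathbb Q(e(1/L),q^{1/L})$. There are only finitely many classes of $(\alpha,\beta)$ modulo integers. Apply Lemma 5(a) to the representative of each class with $0<\alpha_i\le1$. We obtain an enumerable set of true relations, modulo which the $K$-span of the symbols in $\mathcal F$ is finite-dimensional.

For each finite subset $\mathcal B\subset\mathcal F$ containing the basic coefficients of $f$, run the following search.

1. Choose a multiple $P\ge3$ of $L$ so large that Proposition 6 applies at $\omega$ to every member of $\mathcal B$. This expresses those members through finitely many values $c'(-1/\tau)$ with $c'\in\mathcal F$. Since $L$ divides $P$, we have $c'(-1/\tau)=c'(\gamma\tau)$.
2. Enumerate relations until they express each of these $c'$ as a $K$-linear combination of $\mathcal B$.

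Run these searches in parallel. One of them stops, because some finite $\mathcal B$ spans $\mathcal F$ modulo the relations.

For that $\mathcal B$, the vector of its members satisfies (2). The entries of $A$ are sums of products of the functions $A_k$ with rational functions of $e(\gamma\tau/L)$ having algebraic coefficients.

The number $\omega$ is a quadratic irrational. By the Gelfond–Schneider theorem, $e(\omega/L)=(-1)^{2\omega/L}$ is transcendental. So none of the denominators vanishes at $\tau=\omega$. We can therefore compute a smaller disc $U$ on which $A$ is holomorphic, and a bound for $A$ there.

Finally, adjoin $f$ as a first component. It is a combination of $\mathcal B$ with coefficients polynomial in $e(\tau/L)$, so (2) still holds with an enlarged matrix. Bounds for $u$ on compact sets follow from (11). ∎

### Proof of Theorem 1

Multiplying by a nonzero finite sum of monomials changes the order in $q$ by a known amount. By Proposition 4, we may therefore assume that $f\in\mathcal C$, with monomial coefficients of nonnegative order. Any coefficient of such an $f$ can be computed by expanding (9).

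**No parameters.** Here $f=\sum a_mq^{m/L}$ with $a_m\in\mathbb Z[e(1/L)]$. Each Galois conjugate $f^\sigma=\sum\sigma(a_m)q^{m/L}$ is again an explicit element of $\mathcal C$ of the same kind. The proof of Theorem 2 applies to it with no further multiplier.

Apply Theorem 3 to all the conjugates. We obtain $N_0$ such that, if the first nonzero coefficient $a_N$ has index $N\ge N_0$, then $|\sigma(a_N)|<1$ for every $\sigma$. This is impossible, because the norm of a nonzero algebraic integer is a nonzero integer. Hence $f=0$ if and only if $a_m=0$ for all $m<N_0$.

**With parameters.** We use induction on the number of parameters. Let $z_1$ be one of them, and put $f_l=[z_1^l]f$ for $l\in\mathbb Z$. Each $f_l$ lies in $\mathcal C$ and has one parameter fewer.

Treat $z_1$ as the last auxiliary variable. By Lemma 5(b), the contribution of each term of $f$ to the sequence $(f_l)$ satisfies a computable recurrence. Its coefficients lie in $K[q^l]$, where $K$ is generated by $e(1/L)$, $q^{1/L}$ and the remaining parameters.

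By these recurrences, all shifts of the contributions lie in a finite-dimensional space over $K(q^l)$. Linear algebra then gives a nontrivial recurrence for their sum $(f_l)$. It is valid whenever finitely many nonzero polynomials in $q^l$ do not vanish.

A nonzero polynomial over $K$ vanishes at $q^l$ only for $l$ in a computable finite range, as one sees by comparing degrees in $q$. So, outside a computable range, the recurrence holds and its first and last coefficients are nonzero. We can therefore compute $l_0$ such that $f=0$ if and only if $f_l=0$ for all $|l|\le l_0$.

By induction, each of these finitely many $f_l$ has a computable bound. The largest of them is a bound for $f$. ∎
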